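\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\PMGL}{\mathrm{PMGL}}
\newcommand{\SH}{\mathrm{SH}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Global Group Laws and Equivariant Algebraic Cobordism}
\author{Claude}
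\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Levine proved that the cobordism cycles of Levine and Morel present the geometric part of the motivic spectrum $\MGL$. We prove the genuinely equivariant form of this theorem for all diagonalizable groups $A$ in characteristic zero. The presentation has a single geometric relation, and its coefficients come from evaluating Hausmann's universal global group law on equivariant Picard groups. The two sides are linked by an algebraic version of the global group law that Carlisle, Wisdom and Yan attach to Real cobordism. We also prove that the coefficient ring of $A$-equivariant $\MGL$ over a base $S$ is $L_A\otimes_L\MGL^{*,*}(S)$, where $L_A$ is the equivariant Lazard ring. This holds integrally, in all bidegrees and in all characteristics.
\end{abstract}

\tableofcontents

\section{Introduction}

Algebraic cobordism has two constructions. One is Voevodsky's motivic Thom spectrum $\MGL$. The other is the theory $\Omega_*$ of Levine and Morel \cite{LM07}, which is generated by projective morphisms from smooth varieties. Levine and Morel conjectured that $\Omega_*$ is the part of $\MGL$ in bidegrees $(2*,*)$ over a field of characteristic zero. Levine proved this in \cite{Lev09}, using the theorem of Hopkins, Morel and Hoyois \cite{Hoy15}. In particular, both theories take the Lazard ring $L$ as their value on a point.

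Now let $A$ be a diagonalizable group. Applying $\Omega_*$ to approximations of the Borel construction gives an equivariant theory \cite{Kri12,HML13}, which has been used to study fixed loci \cite{Haut26}. It is the analogue of $MU^*(EG\times_G-)$, and it sees only a completion. The analogue of tom Dieck's genuine theory $MU_G$ \cite{tD70} is a Thom spectrum, defined by Khan and Ravi \cite{KR24} in the equivariant motivic category of Hoyois \cite{Hoy17}. The problem we solve is to extend Levine's theorem to this spectrum: to compute its coefficients, and to present its value on every $A$-variety by cycles and relations.

There is earlier work on each side. Liu \cite{Liu13} built a cycle theory from equivariant formal group laws, proved a localization sequence for it, and showed that the equivariant Lazard ring surjects onto its value on a point. Allen and Piessevaux \cite{AP25} described the coefficients of the motivic spectrum in terms of equivariant formal group laws, in their study of finite abelian groups over $\mathbb{C}$. We know of no earlier identification of the motivic theory of general $A$-varieties with a cycle theory.

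To state the result, write $A=D(M)$, where $M$ is the character group. Let $\LL[M]=L_A$ be the equivariant Lazard ring. By Hausmann's theorem \cite{Hau22}, this is $\pi^G_{2*}MU_G$ for $G=\operatorname{Hom}(M,S^1)$. It contains an Euler class $e_\chi$ for each $\chi\in M$. Filtered colimits extend $\LL[-]$ to all abelian groups, so we may evaluate it on an equivariant Picard group.

For an $A$-scheme $X$ over a field, let $\omega^A_*(X)$ be generated by the symbols $[Y\to X,\lambda]$, where $Y$ is smooth, $Y\to X$ is projective and equivariant, and $\lambda\in\LL[\Pic^A Y]$. Apart from additivity, we impose only the relation
\begin{equation}\label{eq:sect}
[Y\to X,\;e_{\cO(D)}\lambda]=[D\to X,\;\lambda|_D]
\end{equation}
for smooth invariant divisors $D\subset Y$. Write $H^A_{*,*}(X)$ for the Borel--Moore homology of $X$ with coefficients in genuine equivariant $\MGL$.

\begin{theorem}\label{thm:main}
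Let $k$ be a field of characteristic zero, $A$ a diagonalizable group over $k$, and $X$ an $A$-quasi-projective scheme. Taking fundamental classes gives an isomorphism
\[
\vartheta:\omega^A_*(X)\xrightarrow{\ \cong\ }H^A_{2*,*}(X).
\]
Moreover, $H^A_{a,b}(X)=0$ for $a<2b$.
\end{theorem}

The homotopical input is the following computation. It holds in every characteristic, so it includes nonreduced groups such as $\mu_p$ in characteristic $p$.

\begin{theorem}\label{thm:coeff}
Let $S$ be a noetherian affine scheme of finite dimension and $A=D(M)$ a diagonalizable group over $S$. There is a natural isomorphism of bigraded rings
\[
\varphi_A:L_A\otimes_L\MGL^{*,*}(S)\xrightarrow{\ \cong\ }\MGL^{*,*}([S/A]).
\]
\end{theorem}

In characteristic zero it follows that $\omega^A_*(\Spec k)\cong L_A$, that $\omega^A_*$ has right exact localization sequences, and that the Borel theory of a smooth $A$-variety is a completion of $\omega^A_*$ (Corollary \ref{cor:end}).

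The starting point is an idea of Carlisle, Wisdom and Yan \cite{CWY25}. They consider Real cobordism for the groups $\mathbb{T}^n\rtimes C_2$ and retain only the degrees $*\rho$. This line forms a global group law, so it receives a map from the initial one, and the map can be examined on geometric fixed points. We use the line $(2*,*)$ of $\MGL$ in the same way, with split tori in place of augmented tori. The resulting map has two uses. On classifying stacks it gives $\varphi_A$, which we show is an isomorphism by induction on subgroups, treating all bidegrees together. On other stacks it turns $\LL[\Pic]$ into a ring of characteristic classes. Equivariant Euler classes are not nilpotent, so they cannot be substituted into the power series of \cite{LM07}. The global group law replaces those series by finite identities.

Section 2 collects the algebra of the universal global group law. Section 3 constructs the motivic global group law and computes its geometric fixed points. Section 4 finds generators for $\omega^A_*$ using only \eqref{eq:sect} and birational geometry. Both theorems are proved in Section 5.

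\subsection{Notation}

\begin{itemize}
\item The base $S$ is as in Theorem \ref{thm:coeff}, and $A=D(M)$ with $M$ finitely generated. A split torus is denoted by $T$.
\item An \emph{$A$-scheme} is an $S$-scheme with an $A$-action that admits an equivariant immersion into the projective space of a representation. A \emph{stack} is a quotient $[X/A]$ of an $A$-scheme, and $BA=[S/A]$.
\item Character groups and Picard groups are written additively, and $\Pic^AY=\Pic[Y/A]$. We abbreviate $e_{\cO(D)}$ to $e_D$.
\item $\A^1(\chi)$ is the line of weight $\chi$, and $\Gm(\chi)$ is the complement of its origin. The bundle $\PP(E)$ parametrizes lines in $E$.
\item Lazard rings are graded by half the topological degree, so $|e_\chi|=-1$.
\end{itemize}

\subsection{Attribution}

Besides \cite{CWY25} and \cite{Hau22}, several arguments have earlier models. The fixed point calculation follows tom Dieck \cite{tD70}, and motivic geometric fixed points for finite groups are due to Gepner and Heller \cite{GH23}. Section 4 adapts the use of blow-ups and hypersurfaces in \cite{LM07} and the degenerations in \cite{LP09}. The induction on dimension in Section 5.2 follows the plan of \cite{Lev09}.

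\section{Global group laws}

We phrase Hausmann's theory in terms of character groups, and then derive the identities that will replace power series.

\begin{definition}[\cite{Hau22}]
A \emph{global group law} is a functor $R$ from finitely generated free abelian groups to commutative graded rings, together with a class $e\in R(\Z)$ of degree $-1$. For $\chi\in M$, let $e_\chi$ be the image of $e$ under $\chi:\Z\to M$. We require that
\[
0\to R(M)\xrightarrow{e_\chi}R(M)\to R(M/\chi)\to0
\]
be exact whenever $\chi$ belongs to a basis of $M$.
\end{definition}

We use the following results. Part (1) is due to Hausmann \cite{Hau22}. Parts (2) and (3) come from the freeness and evenness of $\pi_*^GMU_G$ \cite{Com96}, the latter through the Gysin sequence. For (4), see \cite{Gre01,Hau22}.

\begin{theorem}\label{thm:L}
Let $M$ be a finitely generated abelian group.
\begin{enumerate}
\item The restriction of $\LL[-]$ to free groups is the initial global group law.
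\item $\LL[M]$ is a free module over $L=\LL[0]$.
\item If $\chi\in M$ has infinite order, then $e_\chi$ is a nonzerodivisor and $\LL[M]/e_\chi=\LL[M/\chi]$.
\item Define $\gamma_{\chi,i}\in\LL[M]$ by the congruences
\[
e_{\chi+\tau}\equiv\sum_{i<m}\gamma_{\chi,i}\,e_\tau^i\pmod{e_\tau^m}
\]
in $\LL[M\oplus\Z\tau]$. Then
\[
\LL[M][e_\chi^{-1}:\chi\ne0]=L[\gamma_{\chi,0}^{\pm1},\gamma_{\chi,1},\gamma_{\chi,2},\ldots:\chi\neq0].
\]
\end{enumerate}
\end{theorem}

Characters of finite order can be treated by enlarging the group. Suppose that $\chi\in M$ has order $n$. Choose $h:M\to\Q/\Z$ with $h(\chi)=1/n$, and put
\begin{equation}\label{eq:tilde}
\widetilde M=\{(m,r)\in M\times\Q:h(m)=r\bmod\Z\},\qquad \tilde\chi=(\chi,1/n).
\end{equation}
Then $\tilde\chi$ has infinite order, $\widetilde M/n\tilde\chi=M$, and $\widetilde M/\tilde\chi=M/\chi$. Define $\psi_n\in\LL[\Z\tau]$ by $e_{n\tau}=\psi_ne_\tau$, and let $\psi_n(\chi)$ be its image under $\tau\mapsto\chi$.

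\begin{lemma}\label{lem:alg}
\begin{enumerate}
\item If $\chi\in M$ has finite order $n$, the following sequence is exact:
\[
0\to\LL[M/\chi]\xrightarrow{\psi_n(\chi)}\LL[M]\xrightarrow{e_\chi}\LL[M]\to\LL[M/\chi]\to0.
\]
\item For any abelian group $\Lambda$ and any family of elements $\ell_i\in\Lambda$, we have $\LL[\Lambda]/(e_{\ell_i})=\LL[\Lambda/\langle\ell_i\rangle]$.
\item For $a,b\in\Lambda$ there is $\theta\in\LL[\Lambda]$ with $e_{a+b}=e_a+e_b+\theta e_ae_b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $R=\LL[\widetilde M]$, $e=e_{\tilde\chi}$ and $\psi=\psi_n(\tilde\chi)$. By Theorem \ref{thm:L}(3), the element $\psi e$ is a nonzerodivisor, $\LL[M]=R/\psi e$, and $\LL[M/\chi]=R/e$. This gives (1). Part (2) is now known for a single element of a finitely generated group. The general case follows by iteration and filtered colimits.

For (3) we may assume that $a,b$ is a basis of $\Lambda$. The class $e_{a+b}-e_a-e_b$ vanishes modulo $e_a$, so it has the form $e_ad$. It also vanishes in $\LL[\Lambda]/e_b$, where $e_a$ is a nonzerodivisor. Hence $e_b$ divides $d$.
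\end{proof}

\section{Equivariant motivic cobordism}

In this section we construct the map $\varphi_A$ and show that it becomes an isomorphism when the Euler classes are inverted.

\subsection{The Thom spectrum}

We use the following formalism from \cite{Hoy17,Hoy20,KR24}. Each stack $\cX$ has a stable presentably symmetric monoidal $\infty$-category $\SH(\cX)$ with compact unit. All morphisms have pullback functors. Quasi-projective morphisms have the six operations, with localization and purity, and for smooth such $f$ the functor $f^*$ has a left adjoint $f_\sharp$. Thom spheres of vector bundles extend to invertible objects $\Sigma^\xi\one$, naturally and additively in $\xi\in K(\cX)$.

The category $\SH([X/A])$ is obtained universally from smooth $A$-schemes over $X$ by imposing Nisnevich descent and invariance under affine bundles, and by inverting representation spheres. Smooth affine $A$-schemes generate the unstable category over $S$ under colimits.

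Following \cite[Section 16]{BH21} and \cite{KR24}, define
\begin{equation}\label{eq:MGL}
\MGL_\cX=\colim_{(f,\xi)}f_\sharp\Sigma^\xi\one,\qquad
\MGL^{a,b}(\cX)=[\one,\Sigma^{a,b}\MGL_\cX].
\end{equation}
Here $f:\cU\to\cX$ is smooth and quasi-projective, and $\xi$ lies in the rank zero part $K^\circ(\cU)$ of the $K$-theory space. This is a commutative ring spectrum, and on schemes it is Voevodsky's spectrum. The formula gives ring maps $g^*\MGL\to\MGL$ for all morphisms $g$ of stacks. They are equivalences when $g$ is smooth and quasi-projective.

For a vector bundle $E$ of rank $r$, the object $(\mathrm{id},E-\cO^r)$ of the colimit gives a Thom class $t_E$. Thom classes are natural, multiplicative and invertible. The pullback of $t_E$ along the zero section is the Euler class $e(E)$. As in any oriented theory, classes of bidegree $(2n,n)$ are central.

For an $A$-scheme $X$ with structure map $p:[X/A]\to BA$, put
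\[
H^A_{a,b}(X)=[\Sigma^{a,b}\one,p^!\MGL_{BA}].
\]
These groups have projective pushforwards and long exact localization sequences. If $Y$ is smooth of relative dimension $n$, purity and the Thom isomorphism give
\[
-\cap[Y]:\MGL^{2n-a,n-b}([Y/A])\xrightarrow{\ \cong\ }H^A_{a,b}(Y).
\]
Similarly, the homology of a closed invariant subset of $Y$ is cohomology with supports in that subset.

We will need Euler classes with supports. Let $\ell$ be a line bundle on $\cX$, with a trivialization $s$ over an open substack $\cU$. The Thom space of $\ell$ is the cofiber of $(\ell\setminus0)_+\to\cX_+$. Thus $s:\cU\to\ell\setminus0$ induces a map from $\cX/\cU$ to this Thom space, and $t_\ell$ pulls back to a class
\[
e(\ell,s)\in\MGL^{2,1}(\cX,\cU).
\]
This class is natural in $(\cX,\cU,\ell,s)$ and has three further properties.
\begin{itemize}
\item Forgetting supports sends it to $e(\ell)$.
\item If $D$ is a smooth invariant divisor in a smooth $A$-scheme and $s$ is the canonical section of $\cO(D)$, it corresponds to $[D]$. This is the naturality of purity for the transverse section $s$.
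\item For a unit $f$ on $\cU$, the class $e(\cO,f)$ is the coboundary of $u_f=f^*u$. Here $u\in\MGL^{1,1}(\Gm)$ is the reduced class whose coboundary is the Thom class of the trivial line.
\end{itemize}

The only nonequivariant computation we need for Theorem \ref{thm:main} is the following consequence of the Hopkins--Morel spectral sequence.

\begin{theorem}[\cite{Hoy15,Lev09}]\label{thm:HM}
Let $F$ be a field of characteristic zero. Then $L\cong\MGL^{-2*,-*}(F)$, and $\MGL^{2*-1,*}(F)$ is generated as an $L$-module by the classes $u_f$ with $f\in F^\times$. If $U$ is a smooth $F$-variety, then $\MGL^{a,b}(U)=0$ for $a>2b$.
\end{theorem}

\subsection{The motivic global group law}

For $\chi\in M$, put $U_\chi=[\Gm(\chi)/A]$, with projection $\pi:U_\chi\to BA$. The Thom isomorphism gives a long exact Gysin sequence
\begin{equation}\label{eq:gysin}
\MGL^{*,*}(BA)\xrightarrow{e(\chi)}\MGL^{*,*}(BA)\xrightarrow{\pi^*}\MGL^{*,*}(U_\chi)\xrightarrow{\partial}\MGL^{*,*}(BA),
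\end{equation}
in which we suppress the degree shifts. If $\chi$ has infinite order, then $\chi:A\to\Gm$ is faithfully flat and $U_\chi=B(\ker\chi)$.

\begin{proposition}\label{prop:c}
There are graded ring maps
\[
c:\LL[\Pic\cX]\to\MGL^{-2*,-*}(\cX),
\]
natural in the stack $\cX$, with $c(e_\ell)=e(\ell)$.
\end{proposition}

\begin{proof}
If $A$ is a torus and $\chi$ belongs to a basis, then $\ker\chi$ is a retract of $A$. So $\pi^*$ is surjective in all bidegrees, and \eqref{eq:gysin} breaks into short exact sequences. Hence $M\mapsto\MGL^{-2*,-*}(BD(M))$ is a global group law, and it receives a unique map from $\LL$.

A homomorphism $\Z^r\to\Pic\cX$ determines a map $\cX\to B\Gm^r$ up to isomorphism. We obtain a ring map $\LL[\Z^r]\to\MGL^{-2*,-*}(\cX)$. It kills the Euler classes of elements of the kernel. By Lemma \ref{lem:alg}(2), it factors through the value of $\LL$ on the image of $\Z^r$. Any homomorphism between two such images lifts to their free covers. The maps are therefore compatible and natural, and $c$ is their colimit.
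\end{proof}

Pulling back the expansion of $e_{\tau_1+\tau_2}$ to $\PP^m\times\PP^m$ shows that $c|_L$ classifies the usual formal group law of $\MGL$. Put
\[
N=\MGL^{*,*}(S),\qquad P_A=L_A\otimes_LN,\qquad N_A=\MGL^{*,*}(BA).
\]
The map $c$ and pullback along $BA\to S$ define $\varphi_A:P_A\to N_A$, naturally in $A$.

\subsection{Geometric fixed points}

Since $A$ is linearly reductive, scheme-theoretic fixed points preserve smooth morphisms, Nisnevich squares and affine bundles. They also preserve products, and they send the sphere of a representation $V$ to that of $V^A$. We obtain symmetric monoidal colimit-preserving functors
\[
\Phi:\SH([X/A])\to\SH(X^A).
\]
These commute with pullbacks and with $f_\sharp$, as one checks on generators. Moreover, $\Phi\Sigma^\xi\one\simeq\Sigma^{\xi_0}\one$, where $\xi_0$ is the weight zero part of $\xi|_{X^A}$. This is a natural and additive equivalence for vector bundles, and it extends to $K$-theory by group completion and descent.

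\begin{lemma}\label{lem:phi}
The functor $\Phi$ induces an isomorphism
\[
N_A[e_\chi^{-1}:\chi\ne0]\cong(\Phi\MGL_{BA})^{*,*}(S).
\]
\end{lemma}

\begin{proof}
Let $\mathcal I\subset\SH(BA)$ be the localizing ideal generated by the objects $\Gm(\chi)_+$ with $\chi\neq0$. It is killed by $\Phi$. We claim that $\Phi:\SH(BA)/\mathcal I\to\SH(S)$ is an equivalence.

If a smooth $A$-scheme $Y$ maps to $\Gm(\chi)$, then $Y_+$ is a retract of $(Y\times\Gm(\chi))_+$ and lies in $\mathcal I$. For smooth affine $X$, the ideal of $X^A$ is generated by finitely many functions of nonzero weight. Mayer--Vietoris therefore gives $(X\setminus X^A)_+\in\mathcal I$. The same applies to the complement of the zero section in the normal bundle $\nu$ of $X^A$. Consider
\[
X^A_+\to X_+\to X/(X\setminus X^A)\simeq\mathrm{Th}(\nu).
\]
The second map and the composite are equivalences modulo $\mathcal I$, so the first is too.

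Let $\iota:\SH(S)\to\SH(BA)/\mathcal I$ be induced by the trivial action. Clearly $\Phi\iota\simeq\mathrm{id}$. The inclusions $X^A\to X$ and the universal property of $\SH(BA)$ now give $\iota\Phi\simeq\mathrm{id}$. This proves the claim.

Let $E$ be the telescope that inverts all the $e_\chi$ with $\chi\neq0$ on $\MGL_{BA}$. By the Thom isomorphism, the cofiber of $\MGL_{BA}\to E$ lies in $\mathcal I$. By the Gysin sequence, there are no nonzero maps from objects of $\mathcal I$ to $E$. Thus $E^{*,*}(BA)=(\Phi\MGL_{BA})^{*,*}(S)$. Since the unit is compact, the left side is the stated localization.
\end{proof}

\begin{proposition}\label{prop:phi}
The map $\varphi_A$ is an isomorphism after inverting all $e_\chi$ with $\chi\ne0$.
\end{proposition}

\begin{proof}
Apply $\Phi$ to the colimit \eqref{eq:MGL}, which is indexed by pairs $(X,\xi)$ with $X$ a smooth $A$-scheme. The inclusion of the pairs with trivial action on $X$ has the right adjoint $(X,\xi)\mapsto(X^A,\xi|_{X^A})$. The diagram factors through this right adjoint, and right adjoints are cofinal. We may therefore restrict the colimit to schemes with trivial action.

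For such $X$ we have $K(X\times BA)=\bigoplus_{\chi\in M}K(X)$. This gives an additive equivalence
\begin{align*}
K^\circ(X)\oplus\bigoplus_{\chi\neq0}K(X)&\xrightarrow{\ \simeq\ }K^\circ(X\times BA),\\
(\eta,(\xi_\chi))&\longmapsto\eta+\sum_\chi(\xi_\chi\otimes\chi-\xi_\chi).
\end{align*}
The weight zero part of the image is $\eta-\sum\xi_\chi$. The Thom spectrum functor takes sums to tensor products, and the Thom spectrum of all of $K$ is $\PMGL=\bigoplus_{n\in\Z}\Sigma^{2n,n}\MGL$ \cite[Section 16]{BH21}. Using the automorphism $-1$ on each summand $K$, we get an equivalence of rings
\[
\Phi\MGL_{BA}\simeq\MGL_S\otimes\bigotimes_{\chi\ne0}\PMGL.
\]

Let $x$ be the Euler class of $\cO(1)$ on $\PP^\infty$ coming from the first factor. Let $x_\chi$ be the Euler class of bidegree $(0,0)$ coming from the factor indexed by $\chi$. Write $x_\chi=\sum_{i\ge0}b_{\chi,i}x^{i+1}$. The computation of the homology of $\MGL$ in an oriented theory \cite{NSO09} gives
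\[
(\Phi\MGL_{BA})^{*,*}(S)=N[b_{\chi,0}^{\pm1},b_{\chi,1},b_{\chi,2},\ldots:\chi\ne0].
\]

The class $\cO(1)\otimes\chi-\cO$ corresponds to $\eta=\cO(1)-\cO$ and $\xi_\chi=\cO(1)$. The zero section of $\cO(1)\otimes\chi$ is the identity on fixed points. Hence $\Phi e(\cO(1)\otimes\chi)$ is the ratio of the two Thom classes of $\cO(1)$, which is $(\sum b_{\chi,i}x^i)^{-1}$.

On the other hand, apply $c$ on $BA\times\PP^{m-1}$ to the congruence in Theorem \ref{thm:L}(4). This shows that $e(\cO(1)\otimes\chi)=\sum c(\gamma_{\chi,i})x^i$. So $\varphi_A$ sends the $\gamma_{\chi,i}$ to the coefficients of $(\sum b_{\chi,i}x^i)^{-1}$. These coefficients are again free generators, with the constant one inverted. Theorem \ref{thm:L}(4) and Lemma \ref{lem:phi} complete the proof.
\end{proof}

\section{Construction and properties of $\omega^A_*$}

Here $S=\Spec k$ with $k$ of characteristic zero. Our aim is to show that the cycle groups are generated by resolutions of invariant subvarieties.

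\subsection{Cycles}

\begin{definition}
Let $X$ be an $A$-scheme. A \emph{cycle} on $X$ is an isomorphism class $[Y\to X,\lambda]$, where $Y$ is a smooth $A$-scheme with $[Y/A]$ connected, $Y\to X$ is projective and equivariant, and $\lambda\in\LL[\Pic^AY]$. Its degree is $\dim Y+|\lambda|$. If $[Y/A]$ is disconnected, the symbol denotes the sum over its components. The group $\omega^A_*(X)$ is generated by the cycles, subject to additivity in $\lambda$ and to \eqref{eq:sect}.
\end{definition}

We write $[Y,\lambda]$ when the map is understood, put $[Y]=[Y,1]$, and omit pullbacks of $\lambda$ from the notation. The maps $M\to\Pic^AY$ make $\omega^A_*(X)$ an $L_A$-module, and composition gives projective pushforwards. Define
\[
\vartheta[f:Y\to X,\lambda]=f_*(c(\lambda)\cap[Y]).
\]
The properties of $e(\ell,s)$ show that $\vartheta$ respects \eqref{eq:sect}. It is $L_A$-linear and commutes with pushforwards.

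Choose an embedding $A\subset T$ and put $X'=(X\times T)/A$. Since $[X/A]=[X'/T]$, cycles and relations for $X$ correspond to those for $X'$. Since $BA\to BT$ is smooth, purity identifies $H^A_{*,*}(X)$ with $H^T_{*,*}(X')$. Both identifications shift dimension by $\dim T/A$, and they are compatible with $\vartheta$. \emph{It therefore suffices to prove Theorem \ref{thm:main} for a torus.} For the rest of this section, let $A=T=D(M)$ and write $\omega=\omega^T_*$.

We use resolution of singularities, embedded resolution and elimination of indeterminacy. All three can be achieved by blowing up smooth invariant centers \cite{Kol07}. We also use equivariant weak factorization \cite{AKMW02,AT19}: a projective birational morphism $Y'\to Y$ of smooth $T$-schemes factors into blow-ups and blow-downs along smooth invariant centers, with every intermediate scheme projective over $Y$.

For an integral $T$-scheme $X$, let $M_X\subset M$ be the group of weights of nonzero semi-invariant rational functions, and put $B_X=D(M/M_X)$. The following description of the generic orbits is standard.

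\begin{lemma}\label{lem:generic}
An integral $T$-scheme $X$ has a dense invariant open subset isomorphic to $U_0\times T/B_X$, where $U_0$ is smooth and affine, has trivial action, and has function field $k(X)^T$. Every equivariant vector bundle on $X$ is a sum of characters on some dense invariant open subset.
\end{lemma}

\begin{proof}
Embed $X$ in a projective space. Choose a semi-invariant form that vanishes on the boundary and the singular locus of $X$, but not on $X$. Its nonvanishing locus in $X$ is smooth and affine, with an $M$-graded coordinate ring. After inverting finitely many homogeneous elements, this ring has a unit in each degree belonging to a basis of $M_X$. It is then a Laurent polynomial ring over its degree zero part, which proves the first assertion.

A graded module acquires a homogeneous basis when all nonzero homogeneous elements are inverted. For a finitely generated module it suffices to invert finitely many. This proves the second assertion.
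\end{proof}

\subsection{Blow-ups and projective bundles}

Let $F_n\subset\omega(X)$ be the $L_T$-submodule spanned by the cycles $[Y,\lambda]$ with $\dim Y\le n$. Pushforwards preserve this filtration.

\begin{lemma}\label{lem:blowup}
Let $Y'\to Y$ be the blow-up along a smooth invariant center $C$ with normal bundle $\nu$. For $\lambda\in\LL[\Pic^TY]$ there is a coefficient $\mu$ such that
\[
[Y,\lambda]=[Y',\lambda]+[\PP(\nu\oplus\cO),\mu]\quad\text{in }\omega(Y).
\]
\end{lemma}

\begin{proof}
Let $W$ be the blow-up of $Y\times\PP^1$ along $C\times0$, with trivial action on $\PP^1$. Its fiber over $\infty$ is $Y$. Its fiber over $0$ is $Y'+P$, where $P=\PP(\nu\oplus\cO)$. By Lemma \ref{lem:alg}(3), we have $e_Y=e_{Y'}+(1+\theta e_{Y'})e_P$ on $W$. Multiply by $\lambda$ and apply \eqref{eq:sect}.
\end{proof}

\begin{lemma}\label{lem:flag}
Let $Z$ be a smooth connected $T$-scheme, and let $E$ be an equivariant vector bundle on $Z$ with a full flag of invariant subbundles. Every cycle $[\PP(E),\mu]\in\omega(Z)$ equals $[Z,\mu']$ for some $\mu'$.
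\end{lemma}

\begin{proof}
We induct on the rank $r$, for all $Z$ at once. The case $r=1$ is trivial. For $r\ge2$, let $E'\subset E$ be the subbundle of corank one. The group $\Pic^T\PP(E)$ is generated by $\Pic^TZ$ and the divisor $\PP(E')$. By Lemma \ref{lem:alg}(2),
\[
\mu=\mu_0+e_{\PP(E')}\mu_1\quad\text{with }\mu_0\in\LL[\Pic^TZ].
\]
Relation \eqref{eq:sect} and the inductive hypothesis deal with the second term. So we may assume that $\mu$ comes from $Z$.

On $Z\times\PP^1$, push out $E'\to E$ along the map $E'\to E'(1)$ given by a section vanishing at $0$. The resulting bundle restricts to $E$ at $\infty$ and to $E'\oplus E/E'$ at $0$. The two fibers of its projectivization have the same divisor class, so by \eqref{eq:sect} they give equal cycles. Repeating this, we may assume that $E=\ell_1\oplus\ell_2\oplus V$ is a sum of line bundles.

Put $Q=\PP(\ell_1\oplus\ell_2)$. On $Q\times_Z\PP(E)$, use the coordinates $[x_1:x_2]$ and $[y_1:y_2:\cdots]$ to define the smooth invariant divisors
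\[
G=\{x_1y_2=x_2y_1\},\qquad D_1=\{x_1=0\},\qquad D_2=\{y_2=0\}.
\]
We have $G=D_1+D_2$ in the equivariant Picard group. Lemma \ref{lem:alg}(3) and \eqref{eq:sect} give
\[
[G,\mu]=[D_1,\mu]+[D_2,\mu]+[D_1\cap D_2,\theta\mu].
\]

If $r=2$, then $G$, $D_1$ and $D_2$ are all isomorphic to $\PP(E)$ over $Z$, and $D_1\cap D_2=Z$. Hence $[\PP(E),\mu]=-[Z,\theta\mu]$.

If $r\ge3$, then $D_1=\PP(E)$, while
\[
G=\PP_Q(\cO(-1)\oplus V),\quad D_2=Q\times_Z\PP(\ell_1\oplus V),\quad D_1\cap D_2=\PP(\ell_1\oplus V).
\]
These three are towers of projectivizations of split bundles of rank less than $r$. The inductive hypothesis applies at each stage.
\end{proof}

\begin{lemma}\label{lem:bundle}
Let $E_1,\ldots,E_s$ be equivariant vector bundles on a smooth connected $T$-scheme $Z$, and put $P=\PP(E_1)\times_Z\cdots\times_Z\PP(E_s)$. Every cycle $[P,\mu]\in\omega(Z)$ lies in $F_{\dim Z}$.
\end{lemma}

\begin{proof}
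We induct on $\dim Z$, for all $s$ at once. By Lemma \ref{lem:generic}, the flag bundle of each $E_i$ has an equivariant rational section. After a sequence of blow-ups of $Z$ in smooth invariant centers, these sections become morphisms.

Consider one such blow-up, with center $C$ and normal bundle $\nu$. Its pullback to $P$ is the blow-up along $P|_C$. By Lemma \ref{lem:blowup}, this changes $[P,\mu]$ by a cycle with source $P|_C\times_C\PP(\nu\oplus\cO)$. That cycle lies in $F_{\dim C}$ by induction. We may thus assume that every $E_i$ has a full flag, and apply Lemma \ref{lem:flag} $s$ times.
\end{proof}

\begin{corollary}\label{cor:bir}
Let $[Y\to X,\lambda]$ be a cycle with $\dim Y=n$.
\begin{enumerate}
\item If $Y'\to Y$ is the blow-up along a smooth invariant center $C$, then $[Y,\lambda]-[Y',\lambda]\in F_{\dim C}$.
\item If $[Y'\to X]$ is a cycle and $Y'$ is equivariantly birational to $Y$ over $X$, then $[Y]-[Y']\in F_{n-1}$.
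\item We have $[Y,\lambda]\in L_T[Y]+F_{n-1}$.
\item If $\chi\in M_Y$, then $e_\chi[Y]\in F_{n-1}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) follows from Lemmas \ref{lem:blowup} and \ref{lem:bundle}. For (2), resolve the graph of the birational map, and apply weak factorization and (1).

The coefficient $\lambda$ involves only finitely many line bundles. By Lemma \ref{lem:generic}, each is a character on a dense invariant open subset. By (1) we may blow up until the complement of that subset is a union of smooth invariant divisors $D_j$. The line bundles then lie in the subgroup generated by the characters and the $D_j$. Lemma \ref{lem:alg}(2) gives
\[
\lambda=\lambda_0+\sum_je_{D_j}\lambda_j\quad\text{with }\lambda_0\in L_T,
\]
and \eqref{eq:sect} proves (3). In (4), the line bundle $\chi$ is equivariantly trivial on a dense invariant open subset. The same argument then applies to $\lambda=e_\chi$ with $\lambda_0=0$.
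\end{proof}

\subsection{Generators}

\begin{proposition}\label{prop:gen}
For each closed invariant integral subscheme $Z\subset X$, choose a projective equivariant resolution $\widetilde Z\to Z$. The classes $[\widetilde Z]$ generate $\omega(X)$ as an $L_T$-module.
\end{proposition}

\begin{proof}
Let $[Y\to X]$ be a cycle with image $Z$. By Corollary \ref{cor:bir}(3) and induction on $\dim Y$, it suffices to prove that $[Y]\in L_T[\widetilde Z]+F_{\dim Y-1}$.

By Lemma \ref{lem:generic}, the field $k(Y)$ is generated over $k(Z)$ by finitely many semi-invariant functions. We adjoin these one at a time. Corollary \ref{cor:bir}(2) lets us choose any smooth equivariant model, projective over $X$, at each stage. It therefore suffices to show that
\[
[Y_1]\in L_T[Y_0]+F_{n-1},\qquad n=\dim Y_1,
\]
when $k(Y_1)=k(Y_0)(g)$ with $g$ semi-invariant. Put $W=Y_0\times\PP^1$, where $T$ acts on $\PP^1$ so that $g$ is an equivariant rational map.

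If $g$ is transcendental over $k(Y_0)$, take $Y_1=W$. Lemma \ref{lem:flag} gives $[Y_1]\in F_{n-1}$.

Otherwise $Y_1$ is birational to an invariant prime divisor $H\subset W$. Choose an embedded resolution $W'\to W$. Its centers may be taken to have codimension at least two, and hence dimension at most $n-1$. Write the total transform of $H$ as $H'+\sum n_jE_j$, with smooth components, and take $Y_1=H'$. By Lemma \ref{lem:alg}(2), the classes $e_{H'}$ and $e_H$ agree on $W'$ modulo the $e_{E_j}$. Hence
\[
[H']=[W',e_H]+\sum_j[E_j,\alpha_j]
\]
for some coefficients $\alpha_j$.

Each $E_j$ is birational over $X$ to a projective bundle over one of the centers. So $[E_j,\alpha_j]\in F_{n-1}$, by Corollary \ref{cor:bir}(2),(3) and Lemma \ref{lem:bundle}. By Corollary \ref{cor:bir}(1), we have $[W',e_H]\equiv[W,e_H]$ modulo $F_{n-1}$. Finally, $[W,e_H]=[Y_0,\mu]$ by Lemma \ref{lem:flag}, and this lies in $L_T[Y_0]+F_{n-1}$ by Corollary \ref{cor:bir}(3).
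\end{proof}

\section{The comparison maps}

We first prove that $\varphi_A$ is an isomorphism over any base $S$. We then apply this to the generic orbits of a $T$-variety in order to study $\vartheta$.

\subsection{The coefficient ring}

\begin{lemma}\label{lem:step}
Let $0\ne\chi\in M$, and put $B=\ker\chi$ and $e=e_\chi$. Assume that $\varphi_B$ is an isomorphism.
\begin{enumerate}
\item The map $P_A/e\to N_A/e$ is injective.
\item The map $\ker(e|P_A)\to\ker(e|N_A)$ is surjective.
\item If $\varphi_A$ is surjective, the map in \textup{(2)} is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $P_A/e=P_B$, and the composite $P_A/e\to N_A/e\to N_B$ is $\varphi_B$. This proves (1), and shows that $N_A\to N_B$ is onto.

Suppose that $\chi$ has infinite order. Then \eqref{eq:gysin} shows that $\ker(e|N_A)=0$. By Theorem \ref{thm:L}(2),(3), also $\ker(e|P_A)=0$. This proves (2) and (3).

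Suppose now that $\chi$ has finite order $n$, and put $\psi=\psi_n(\chi)$. The sequence in Lemma \ref{lem:alg}(1) consists of free $L$-modules, so it stays exact after tensoring with $N$. Thus
\[
\ker(e|P_A)=\psi P_A.
\]

We next describe $U_\chi$. Let $\widetilde A=D(\widetilde M)$, with $\widetilde M$ as in \eqref{eq:tilde}. The substitution $(z,w)\mapsto(z,z^n/w)$ gives
\[
U_\chi=[(\Gm(\tilde\chi)\times\Gm(n\tilde\chi))/\widetilde A]\cong BB\times\Gm.
\]
The second projection is the invariant function $z^n$ on $\Gm(\chi)$. Let $q$ be the first projection, and put $v=u_{z^n}$. Then $\MGL^{*,*}(U_\chi)$ is free over $N_B$ on $1$ and $v$. The maps $\pi$ and $q$ agree after composition with the maps to $B\widetilde A$, and $P_{\widetilde A}\to P_A$ is onto. Hence
\begin{equation}\label{eq:piq}
\pi^*\varphi_A(x)=q^*\varphi_B(x\bmod e)\qquad\text{for }x\in P_A.
\end{equation}

We claim that $\partial v=\pm\varphi_A(\psi)$. Over $B\Gm$, the power map $\A^1(\tau)\to\A^1(n\tau)$ induces a map of Thom spaces. It pulls $t_{n\tau}$ back to $\psi't_\tau$ for some class $\psi'$. Restricting to the zero section gives $e(n\tau)=\psi'e(\tau)$. Since $e(\tau)$ is a nonzerodivisor, $\psi'=c(\psi_n)$. Now pull back along $\chi:BA\to B\Gm$. The line $n\chi$ is trivial, and its Thom class is the coboundary of $u$. The claim follows from the naturality of the coboundary.

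By \eqref{eq:piq}, the $P_A$-module $\MGL^{*,*}(U_\chi)$ is generated by $1$ and $v$. Therefore
\[
\ker(e|N_A)=\operatorname{im}\partial=\varphi_A(\psi P_A),
\]
which proves (2).

If $\varphi_A$ is onto, then $\ker\partial=\pi^*N_A=q^*N_B$. Let $x\in P_A$ be homogeneous with $\varphi_A(\psi x)=0$. Then $q^*\varphi_B(x\bmod e)\,v$ lies in $\ker\partial=q^*N_B$. Since $1,v$ is a basis, this forces $x\in eP_A$. Hence $\psi x=0$, which proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coeff}]
Subgroups of $M$ satisfy the ascending chain condition. By noetherian induction, we may assume the theorem for $\ker\chi$ for every $\chi\ne0$.

We show that each such $e=e_\chi$ acts injectively on the cokernel of $\varphi_A$. Suppose that $ey=\varphi_A(x)$. By Lemma \ref{lem:step}(1), we can write $x=ex'$. Then $y-\varphi_A(x')$ is killed by $e$, so it lies in the image of $\varphi_A$ by Lemma \ref{lem:step}(2). Hence $y$ does too.

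The cokernel therefore embeds in its localization at these Euler classes. That localization is zero by Proposition \ref{prop:phi}, so $\varphi_A$ is surjective. By Lemma \ref{lem:step}(3), each $e_\chi$ now acts injectively on $\ker\varphi_A$. The same proposition shows that this kernel is zero.
\end{proof}

\subsection{The cycle map}

We return to a field $k$ of characteristic zero and a torus $T$, and write $H=H^T$. The remaining ingredient is the boundary of a unit.

\begin{lemma}\label{lem:div}
Let $Y$ be a smooth connected $T$-scheme and $f$ a nonzero invariant rational function on $Y$. Suppose that $\operatorname{div}f=\sum_{j=1}^mn_jD_j$ with each $D_j$ smooth, and put $D=\bigcup D_j$. There is an element $z_f\in\omega(D)$ which maps to zero in $\omega(Y)$ and satisfies
\[
\vartheta(z_f)=\partial(u_f\cap[Y\setminus D])\in H_{2*,*}(D).
\]
\end{lemma}

\begin{proof}
Let $\tau_1,\ldots,\tau_m$ be the standard basis of $\Z^m$, and put $\ell=\sum n_j\tau_j$. By Lemma \ref{lem:alg}(2), we can write $e_\ell=\sum\alpha_je_{\tau_j}$ in $\LL[\Z^m]$. Substitute $\cO(D_j)$ for $\tau_j$, and put
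\[
z=\sum_j[D_j,\alpha_j]\in\omega(D).
\]
By \eqref{eq:sect}, the image of $z$ in $\omega(Y)$ is $[Y,e_{\operatorname{div}f}]$. This is zero, because $f$ trivializes $\cO(\operatorname{div}f)$ equivariantly.

Consider the stack $\cX=[\A^m/\Gm^m]$, whose coordinates $s_j$ are sections of the $\tau_j$. Its open substack $\cU=\{s_1\cdots s_m\ne0\}$ is $\Spec k$. Restriction from $\cX$ to $\cU$ is split surjective in all bidegrees, so $\MGL^{*,*}(\cX,\cU)\to\MGL^{*,*}(\cX)$ is injective. It follows that
\[
e\Bigl(\ell,\prod_js_j^{n_j}\Bigr)=\sum_jc(\alpha_j)\,e(\tau_j,s_j)\quad\text{in }\MGL^{2,1}(\cX,\cU),
\]
since both sides map to $e(\ell)$.

Pull this identity back along the map $[Y/T]\to\cX$ that classifies the divisors $D_j$. The left side becomes $e(\cO,f)$, which is the coboundary of $u_f$. The right side corresponds to $\vartheta(z)$. So we may take $z_f=\pm z$, according to the sign convention for $\partial$.
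\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
As explained in Section 4.1, we may take $A=T$. Neither side changes if $X$ is replaced by its reduction. On an open subset $U=U_0\times T/B$ as in Lemma \ref{lem:generic}, Theorem \ref{thm:coeff} with base $U_0$ gives
\begin{equation}\label{eq:stratum}
\MGL^{*,*}([U/T])=L_B\otimes_L\MGL^{*,*}(U_0).
\end{equation}
By Theorem \ref{thm:HM}, we have $H_{a,b}(U)=0$ for $a<2b$. Localization and noetherian induction give the same vanishing for $X$.

We prove that $\vartheta$ is bijective by induction on $d=\dim X$, starting with the empty scheme. Let $X_i$ be the components of dimension $d$. Choose resolutions $\widetilde X_i$, and put $B_i=B_{X_i}$ and $K_i=k(X_i)^T$. Define
\[
\omega'=\colim_Z\omega(Z),\qquad H'=\colim_ZH_{2*,*}(Z),
\]
where $Z$ runs over the closed invariant subsets of dimension less than $d$. By induction, $\vartheta:\omega'\to H'$ is an isomorphism.

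Take the colimit of the localization sequences of the pairs $(X,Z)$. Using \eqref{eq:stratum}, Theorem \ref{thm:HM} and the continuity of $\MGL$, we get an exact sequence of $L_T$-modules
\begin{equation}\label{eq:loc}
\bigoplus_iL_{B_i}\otimes_L\MGL^{2*-1,*}(K_i)\xrightarrow{\ \partial\ }H'\to H_{2*,*}(X)\to\bigoplus_iL_{B_i}.
\end{equation}
The last map sends $\vartheta[\widetilde X_i]$ to the unit of $L_{B_i}$, and $L_T\to L_{B_i}$ is onto. Hence $\vartheta$ is surjective.

Now suppose that $\vartheta(x)=0$. By Proposition \ref{prop:gen}, we can write
\[
x\equiv\sum_i\lambda_i[\widetilde X_i],\qquad\lambda_i\in L_T,
\]
modulo the image of $\omega'$. By \eqref{eq:loc}, each $\lambda_i$ maps to zero in $L_{B_i}$. By Lemma \ref{lem:alg}(2), it lies in the ideal generated by the $e_\chi$ with $\chi\in M_{X_i}$. Corollary \ref{cor:bir}(4) then gives $\lambda_i[\widetilde X_i]\in F_{d-1}$. Thus $x$ is the image of some $z\in\omega'$.

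By exactness, $\vartheta(z)$ lies in the image of $\partial$. By Theorem \ref{thm:HM}, it is an $L_T$-linear combination of classes $\partial u_f$ with $f\in K_i^\times$. For each such $f$, choose an equivariant resolution $Y\to X_i$ on which $\operatorname{div}f$ has smooth components. Push the element $z_f$ of Lemma \ref{lem:div} forward to $\omega'$. Boundary maps commute with projective pushforward, so $\vartheta(z_f)=\partial u_f$ in $H'$.

Since $\vartheta$ is injective on $\omega'$, the element $z$ is an $L_T$-linear combination of the $z_f$. Each of these maps to zero in $\omega(X)$. Therefore $x=0$.
\end{proof}

\subsection{Consequences}

Let $\chi_1,\ldots,\chi_r$ generate $M$. Then $I=(e_{\chi_1},\ldots,e_{\chi_r})$ is the kernel of $L_A\to L$. The group $A$ acts freely on $W_n=\prod_i(\A^1(\chi_i)^n\setminus0)$. The Borel equivariant cobordism of a smooth $A$-scheme $X$ is the degreewise limit of the groups $\Omega^*((X\times W_n)/A)$ \cite{Kri12,HML13}.

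\begin{corollary}\label{cor:end}
Let $A$ be a diagonalizable group over a field $k$ of characteristic zero.
\begin{enumerate}
\item The map $L_A\to\omega^A_*(\Spec k)$ is an isomorphism.
\item For a closed invariant subscheme $Z$ of an $A$-scheme $X$, the sequence
\[
\omega^A_*(Z)\to\omega^A_*(X)\to\omega^A_*(X\setminus Z)\to0
\]
is exact.
\item If $X$ is smooth of pure dimension $d$, the degreewise $I$-adic completion of $\omega^A_{d-*}(X)$ is the Borel equivariant cobordism of $X$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) combines Theorems \ref{thm:main}, \ref{thm:coeff} and \ref{thm:HM}. Part (2) is the localization sequence for $H^A$, whose next term vanishes by Theorem \ref{thm:main}.

For (3), apply the Gysin sequences of the bundles $\chi_i^{\oplus n}$ one after another. The vanishing in Theorem \ref{thm:main} gives
\[
\MGL^{2*,*}([X/A])/(e_{\chi_1}^n,\ldots,e_{\chi_r}^n)\cong\MGL^{2*,*}((X\times W_n)/A).
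\]
The right side is $\Omega^*((X\times W_n)/A)$ by \cite{Lev09}. The ideals on the left are cofinal with the powers of $I$, so passing to the limit proves the claim.
\end{proof}

\end{document}
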